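# BERGER'S HOLONOMY THEOREM FOR HILBERT MANIFOLDS AND THE HOLONOMY OF LOOP GROUPS

Claude

*Autonomous unpublished manuscript*

## Abstract

We extend Berger's classification of Riemannian holonomy groups to infinite dimensions. If the restricted holonomy group of an infinite dimensional Riemannian Hilbert manifold is irreducible, then either the manifold is locally symmetric, or the strong closure of this group is one of $O(H)$, $U(H)$, $Sp(H)$, $Sp(H)\cdot Sp(1)$. No compactness or summability is required of the curvature. As an application we determine, up to norm closure, the holonomy groups of the Sobolev current groups and of the Kähler loop group.

## Résumé

Nous étendons à la dimension infinie la classification de Berger. Si le groupe d'holonomie restreint d'une variété riemannienne hilbertienne de dimension infinie est irréductible, ou bien la variété est localement symétrique, ou bien l'adhérence forte de ce groupe est $O(H)$, $U(H)$, $Sp(H)$ ou $Sp(H)\cdot Sp(1)$. Nous en déduisons, à adhérence en norme près, l'holonomie des groupes de courants et du groupe des lacets kählérien.

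## Introduction

An algebraic part (sections 1–4), on Lie algebras of bounded operators, is followed by a geometric part (sections 5–7), in which we classify holonomy groups in infinite dimensions and compute those of current groups.

The question comes from [CDMP]. Cardona, Ducourtioux, Magnot and Paycha use weighted traces to define Ricci curvature and first Chern forms on a class of Hilbert manifolds containing Freed's current groups [F]. They ask for the holonomy groups of these manifolds, which they expect to be non trivial although the unitary group of a Hilbert space is contractible [Ku]. In finite dimensions, the possible groups are given by Berger's theorem [Be]. Our main result (Theorem 3) is its counterpart for all Hilbert manifolds:

> *If the restricted holonomy group of a connected infinite dimensional Riemannian Hilbert manifold is irreducible, then either $\nabla R=0$, or its strong closure is $O(H)$, $U(H)$, $Sp(H)$ or $Sp(H)\cdot Sp(1)$.*

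Thus there is no exceptional holonomy in infinite dimensions. The special unitary group does not appear separately because the groups $SU(n)$ have strongly dense union in $U(H)$.

We begin with the algebraic part. The proofs of Berger, Simons [Si] and Olmos [O1, O2] rely on highest weights, traces or compactness of orbits. None of these is available here. Curvature operators need not be compact, as the complex projective space of a Hilbert space shows. A priori, the holonomy algebra could be built from a factor of type II or III, and have no weight vectors at all.

As in [Si], we distinguish two cases, according to whether some plane is flat for all the curvature tensors of the system.

If there is such a plane, we show that the curvature is invariant (section 2). We borrow from Olmos the idea of restricting the curvature to the normal spaces of orbits along a line. The finitely many singular points of the line are replaced by the spectrum of a unitary operator, and a separate estimate deals with the continuous spectrum.

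If there is no such plane, the holonomy algebra is topologically transitive on the sphere. Here we need an infinite dimensional version of the theorem of Montgomery, Samelson and Borel [MS, Bo], which we prove in sections 3 and 4. The proof uses ideas from Jordan theory: ad-nilpotent elements [Bk], the functional calculus of Jordan triples [Ka], and extremal elements [ZK, CSUW].

We then come to geometry. Earlier work concerns classical Lie algebras of operators [H], Hermitian symmetric Hilbert manifolds [Ka], symmetric spaces whose curvature operator has a fixed sign [Du], and the Ambrose–Singer theorem in infinite dimensions [Ma]. To our knowledge, no classification was known in the non symmetric case. We do not classify the symmetric spaces themselves.

Sections 6 and 7 answer the question of [CDMP] for its main examples. For a compact simple Lie group $G$, the norm closure of the restricted holonomy group of $H^s(M,G)$ is the identity component of the group of orthogonal operators of the form "$1+$ compact". For the $H^{1/2}$ loop group, it is the group of all unitary operators of this form. These groups have the homotopy types of $SO(\infty)$ and $U(\infty)$ [Pa].

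## 1. Holonomy systems on a Hilbert space

*We carry Simons' holonomy systems over to Hilbert spaces and split them into irreducible ones. We then show that an irreducible system is generated by the curvature operators through any one vector.*

• *Conventions*

Let $H$ be a real Hilbert space and $V$ its complexification, with complex bilinear form $(\cdot,\cdot)$. Multilinear maps on $H$ are extended to $V$ by complex linearity. All operators are bounded. Unless otherwise stated, a space of operators is called *closed* if it is ultraweakly closed. Products are separately continuous for this topology. *Irreducible* means without non trivial closed invariant subspaces.

We use two classical facts.

(a) The commutant of an irreducible set of operators on $H$, stable under adjoints, is a division algebra $\mathbb D=\mathbb R,\mathbb C$ or $\mathbb H$. The closed algebra generated by this set consists of all $\mathbb D$-linear operators [Li].

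(b) If $[A,B]$ commutes with $A$, it is quasinilpotent [Kl]. Hence it vanishes if it is also self-adjoint or skew.

We write $\mathfrak u_{\mathbb D}(H)$ for the Lie algebra of skew $\mathbb D$-linear operators, that is $\mathfrak o(H)$, $\mathfrak u(H)$ or $\mathfrak{sp}(H)$.

• *Holonomy systems*

A *curvature tensor* is a bounded 4-linear form $R(x,y,z,w)=\langle R(x,y)z,w\rangle$ on $H$ which is skew in $(x,y)$ and in $(z,w)$, is invariant under the exchange of these pairs, and satisfies the Bianchi identity $R(x,y)z+R(y,z)x+R(z,x)y=0$. A skew operator $A$ acts on curvature tensors by
$$(A\cdot R)(x,y)=[A,R(x,y)]-R(Ax,y)-R(x,Ay).\tag{1.1}$$

Let $\mathcal R$ be a vector space of curvature tensors, and let $\mathfrak g$ be the closed span of their values $R(x,y)$. We call $(\mathfrak g,\mathcal R)$ a *holonomy system* if $\mathfrak g\cdot\mathcal R\subset\mathcal R$. By (1.1), $\mathfrak g$ is then a Lie algebra. Its complexification is denoted by $\mathfrak L$.

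For $a\in H$, let $\mathfrak g_a=\{A\in\mathfrak g: Aa=0\}$ and $\nu_a=(\mathfrak ga)^\perp$. The space $\nu_a$ contains $a$ and is stable under $\mathfrak g_a$. By the pair symmetry,
$$\nu_a=\{x\in H:\ R(a,x)=0\ \ \forall R\in\mathcal R\}.\tag{1.2}$$
A *flat pair* is an orthonormal pair $(a,b)$ with $\langle\mathfrak ga,b\rangle=0$. This notion depends only on $\mathfrak g$.

**Proposition 1.** *Let $H_0$ be the common kernel of $\mathfrak g$. Then $H_0^\perp$ is the Hilbert sum of the irreducible invariant subspaces $H_i$ it contains, and $R(H_i,H_j)=0$ for $i\ne j$. A skew operator normalizing $\mathfrak g$ preserves $H_0$ and each $H_i$.*

**Proof:** If $W$ is a closed invariant subspace, then $R(W,W^\perp)=0$ by (1.2), and $R(W,W)W^\perp=0$ by the Bianchi identity. So each $R$ splits along any orthogonal decomposition into invariant subspaces.

Take a maximal orthogonal family $(H_i)$ of irreducible invariant subspaces of $H_0^\perp$. Let $W$ be the orthogonal complement of their sum in $H_0^\perp$. Every non zero invariant subspace of $W$ splits further. Given $x\in W$ and $\epsilon>0$, repeated splitting and Zorn's lemma yield an invariant decomposition $W=\bigoplus W_j$ in which all components of $x$ have norm at most $\epsilon$. Then
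$$|R(x,y,z,w)|\le\|R\|\sum_j\|x_j\|\|y_j\|\|z_j\|\|w_j\|\le\epsilon\|R\|\|y\|\|z\|\|w\|.$$
Hence $x\in H_0$, and $W=0$.

Any irreducible invariant subspace of $H_0^\perp$ is acted on non trivially by some $R(x,y)$ with $x,y$ in one $H_i$. It therefore meets $H_i$ and equals it. Finally, a one parameter orthogonal group normalizing $\mathfrak g$ preserves $H_0$ and permutes the $H_i$ continuously, so it fixes them. •

• *Jacobi operators*

**Lemma 1.** *If $R(z,a)a=0$ for all $R\in\mathcal R$, then $z\in\nu_a$. Equivalently, the vectors $R(x,a)a$ span a dense subspace of $\overline{\mathfrak ga}$.*

**Proof:** The two statements are equivalent because the operators $R(\cdot,a)a$ are symmetric. Let $Z\supset\nu_a$ be their common kernel. It is stable under $\mathfrak g_a$ by (1.1). Put $Z_1=Z\cap\overline{\mathfrak ga}$, and fix $z\in Z_1$ and $R\in\mathcal R$. The operator $A=R(z,a)$ lies in $\mathfrak g_a$, so it preserves $\nu_a$, $Z_1$ and $Z^\perp$. We show that it vanishes on each of them. We shall use the relation $(B\cdot R)(z,a)a=0$, that is
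$$R(Bz,a)a+R(z,Ba)a+R(z,a)Ba=0\qquad(B\in\mathfrak g).\tag{1.3}$$

For $x,y\in\nu_a$, the Bianchi identity gives $R(x,y)a=0$, hence $\langle Ax,y\rangle=0$.

Next, pair (1.3) with $y\in Z_1$. The first term drops out, so $R(z,u,a,y)+R(z,a,u,y)=0$ for $u\in\overline{\mathfrak ga}$. Thus the trilinear form $R(z,a,u,y)$ on $Z_1$ is invariant under cyclic permutations of $(z,u,y)$. Its cyclic sum is zero by the Bianchi identity, so it vanishes.

It remains to treat $Z^\perp$. Put $Tp=R(p,a)a$ and $Mp=R(p,a)z$. Then $R(z,p)a=-M^*p$, and the Bianchi identity reads $A=M-M^*$. With $B=R(p,a)$, (1.3) becomes $TM-M^*T+AT=0$. Setting $N=M+M^*$, we obtain
$$[T,N]+TA+3AT=0.$$
Adding this relation to its adjoint gives $AT=TA$. So the skew operator $[T,N]=-4AT$ commutes with $T$, and vanishes by (b). Hence $A$ is zero on the closure of the range of $T$.

The orthogonal complement of this range in $Z^\perp$ is $Z^\perp\cap\ker T$. If $p$ lies in it, then $R(p,a)\in\mathfrak g_a$, so $Mp\in Z$. Hence $\langle Ap,y\rangle=\langle Mp,y\rangle-\langle My,p\rangle=0$ for $p,y\in Z^\perp\cap\ker T$. Thus $A=0$, and $z\in\nu_a$ by (1.2). •

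**Lemma 2.** *If $\mathfrak g$ is irreducible and $a\ne0$, the operators $R(a,x)$, for $R\in\mathcal R$ and $x\in H$, generate $\mathfrak g$ as a closed Lie algebra.*

**Proof:** Let $\mathfrak i$ be the closed Lie algebra they generate, and let
$$W=\{u\in H:\ R(u,x)\in\mathfrak i\ \text{ for all }R,x\}.$$
This closed subspace contains $a$ and is stable under $\mathfrak i$ by (1.1). For $u\in W$ we have $R(x,u)u\in\mathfrak iu\subset W$, so $\mathfrak gu\subset W$ by Lemma 1. Hence $W=H$. •

## 2. Holonomy systems with a flat pair

*In this section $(\mathfrak g,\mathcal R)$ is an irreducible holonomy system. We prove that one flat pair forces all its curvature tensors to be invariant. The letter $C$ denotes absolute constants.*

• *Almost normal vectors*

For a unit vector $c\in H$ and $x\in V$, set
$$|x|_c=\sup\{\|R(c,x)\|:\ R\in\mathcal R,\ \|R\|\le1\}.$$

**Lemma 3.** *Let $R,R'\in\mathcal R$ have norm at most $1$. Let $x_1,\dots,x_4\in V$ satisfy $\|x_j\|\le 1$ and $|x_j|_c\le\epsilon$. Then for $z\in V$,*
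$$|(R'(c,z)\cdot R)(x_1,x_2,x_3,x_4)|\le C\epsilon\|z\|.$$

**Proof:** For $S\in\mathcal R$ with $\|S\|\le1$, the Bianchi identity gives
$$\|S(x,y)c\|\le |x|_c\|y\|+\|x\|\,|y|_c.\tag{2.1}$$
Let $B=R(x_k,x_l)$ and $v=Bx_m$. Then $\|Bc\|\le2\epsilon$, and
$$S(c,v)=[B,S(c,x_m)]-S(Bc,x_m)-(B\cdot S)(c,x_m).$$
Therefore $|v|_c\le C\epsilon$. The quantity to be estimated is a sum of four terms of the form
$$\pm(R'(c,z)x_j,v)=\pm(R'(x_j,v)c,z),$$
and (2.1) applies to each of them. •

In finite dimensions, the following consequence is due to Olmos [O2].

**Corollary 1.** *For $A\in\mathfrak g$ and $R\in\mathcal R$, the 4-linear form $A\cdot R$ vanishes on $\nu_c$.*

**Proof:** The operators $A$ for which this holds for all $R$ form a closed Lie subalgebra. It contains every $R'(c,z)$ by Lemma 3 with $\epsilon=0$, so it equals $\mathfrak g$ by Lemma 2. •

• *The unitary operator of a flat pair*

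Let $(a,b)$ be a flat pair and $w=a+ib$. For $R\in\mathcal R$ put $T^R=R(\cdot,w)w$.

**Lemma 4.** *There is a unitary operator $U$ on $V$, symmetric for $(\cdot,\cdot)$, such that $U(Aw)=A\bar w$ for $A\in\mathfrak L$. For all $R\in\mathcal R$ and $u\in V$,*
$$R(\bar w,u)=R(w,Uu),\qquad UT^R=T^RU.\tag{2.2}$$
*If $T^R=0$, then $R(\cdot,a)a=0$.*

**Proof:** We have $(Aw,\bar w)=0$ for all $A\in\mathfrak L$. Applying this to $[A^*,A]$, and using $A^*=-\bar A$, gives $\|Aw\|=\|A\bar w\|$. So $Aw\mapsto A\bar w$ is an isometry of $\overline{\mathfrak Lw}$ onto $\overline{\mathfrak L\bar w}$.

We claim that both spaces equal $P=\overline{\mathfrak La+\mathfrak Lb}$. Suppose that $(\mathfrak Lw,u)=0$, that is, $R(w,u)=0$ for all $R$. Since $R(w,\bar w)=0$, the Bianchi identity shows that $B=R(\bar w,u)$ kills $w$. It then kills $\bar w$ as well. As $B=2R(a,u)=-2iR(b,u)$, we get $R(u,a)a=R(u,b)b=0$. Lemma 1, applied to the real and imaginary parts of $u$, gives $(P,u)=0$. This proves the claim for $w$, and conjugation proves it for $\bar w$.

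Extend the isometry by the identity on $P^\perp$ to obtain $U$. It is symmetric because $([A,B]w,\bar w)=0$ for $A,B\in\mathfrak L$. Hence $(A\bar w,u)=(Aw,Uu)$, which is the first relation in (2.2). By the Bianchi identity,
$$UT^Rx=R(x,w)\bar w=R(x,\bar w)w=T^RUx.$$
Finally $R(x,\bar w)\bar w=UT^RUx$, which gives the last assertion. •

**Theorem 1.** *If an irreducible holonomy system has a flat pair, then $\mathfrak g\cdot\mathcal R=0$.*

**Proof:** Fix $R,R'\in\mathcal R$ of norm at most $1$. For $z\in V$, let $T_z=T^S$ with $S=R'(w,z)\cdot R$. This operator commutes with $U$ and depends linearly and continuously on $z$. We first show that $T_z=0$.

For $\zeta=e^{2i\theta}$, let $c=\mathrm{Im}(e^{i\theta}w)$, a unit vector in the plane of $a$ and $b$. Since $\bar w-\zeta w=-2ie^{i\theta}c$, (2.2) gives
$$-2ie^{i\theta}\,S(c,u)=S(w,(U-\zeta)u)\qquad(S\in\mathcal R,\ u\in V).\tag{2.3}$$
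In particular $|u|_c\le C\|(U-\zeta)u\|$. We also have $|w|_c=0$.

Let $I$ be an arc of length at most $\epsilon$ containing $\zeta$, and let $V_I$ be the corresponding spectral subspace of $U$. It is stable under $T_z$. It is also stable under complex conjugation, because $\bar U=U^{-1}$.

Write $z=z_1+z_2$, where $z_1$ is the spectral component of $z$ at distance less than $\delta$ from $\zeta$. Then $z_2=(U-\zeta)z'$ with $\|z'\|\le\|z\|/\delta$. By (2.3), $R'(w,z_2)$ is a multiple of $R'(c,z')$ by a scalar of modulus $2$. Applying Lemma 3 to $(x,w,w,y)$ with $x,y\in V_I$, we obtain
$$\|T_z|_{V_I}\|\le C\big(\|z_1\|+\epsilon\delta^{-1}\|z\|\big).\tag{2.4}$$

Suppose that the spectral measure of $z$ has no atoms. Then $\|z_1\|\to0$ as $\delta\to0$, uniformly in $\zeta$. Partition the circle into short arcs, and let $\epsilon\to0$, then $\delta\to0$. This gives $T_z=0$.

Suppose that $Uz=\zeta_0z$. On arcs at distance at least $\delta$ from $\zeta_0$ we have $z_1=0$. Hence (2.4) shows that $T_z$ vanishes on $\ker(U-\zeta_0)^\perp$. By (2.3), both $w$ and $\ker(U-\zeta_0)$ lie in the complexification of $\nu_c$, where $c$ corresponds to $\zeta_0$. So $T_z$ vanishes on $\ker(U-\zeta_0)$ by Corollary 1.

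These two kinds of vectors span a dense subspace, so $T_z=0$ for all $z$.

Now consider the set of $A\in\mathfrak L$ such that $T^{A\cdot R}=0$ for all $R$. It is a closed Lie subalgebra containing every $R'(w,z)$. By (2.2) it contains every $R'(\bar w,z)$, hence every $R'(a,z)$. By Lemma 2 it equals $\mathfrak L$.

Let $\mathcal S$ be the span of $\mathfrak g\cdot\mathcal R$. It is stable under $\mathfrak g$, so it defines a holonomy system of its own. We have shown that $S(\cdot,a)a=0$ for all $S\in\mathcal S$. Lemma 1, applied to this system, gives $S(a,\cdot)=0$. The vectors $x$ with $S(x,\cdot)=0$ for all $S\in\mathcal S$ form a closed $\mathfrak g$-invariant subspace containing $a$. Hence $\mathcal S=0$. •

## 3. Commuting $\mathfrak{sl}_2$-triples

*No curvature tensor enters this section. Here $\mathfrak L$ is any closed complex Lie algebra of operators on a complex Hilbert space $V$, stable under adjoints. We construct a substitute for a root decomposition.*

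• *Triples and frames*

By a *triple* we mean a non zero $e\in\mathfrak L$ such that $h=[e,e^*]$ satisfies $[h,e]=2e$. Two triples *commute* if $[e,e']=[e,e'^*]=0$.

Commuting triples $e_1,\dots,e_n$ integrate to a norm continuous unitary representation of $SU(2)^n$. Hence $V$ and $\mathfrak L$ are finite sums of weight spaces for $h_1,\dots,h_n$. The weights lie in $\mathbb Z^n$, and they remain weights when signs of coordinates are changed.

Put $|\beta|=\sum|\beta_i|$. We call $(e_1,\dots,e_n)$ a *frame* if $|\beta|\le2$ for every weight $\beta$ of $\mathfrak L$. By $\mathfrak{sl}_2$ theory, this is equivalent to $(\mathrm{ad}\sum e_i)^3=0$ on $\mathfrak L$.

For a frame $e$ of length one, let $\mathfrak L_2(e)$ be the $2$-eigenspace of $\mathrm{ad}\,h$. We call $e$ *extremal* if $\mathfrak L_2(e)=\mathbb Ce$. In that case $[e,[e,\mathfrak L]]=\mathbb Ce$.

**Lemma 5.** *(i) If $\mathfrak L$ is not abelian, it has a frame of length one.*

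*(ii) If $e$ is a frame of length one which is not extremal, then $\mathfrak L_2(e)$ contains two commuting triples.*

**Proof:** Let $K\in\mathfrak L$ be self-adjoint and not central. In case (ii), take $K=h$. The spectrum of $\mathrm{ad}\,K$ on $\mathfrak L$ is real and symmetric, with maximum $\lambda>0$. Let $\mathfrak L^t$ be the Arveson spectral subspace of $[t,\infty)$ for the group $\mathrm{Ad}\,e^{isK}$ [Ar]. These spaces are closed and satisfy:

- $[\mathfrak L^t,\mathfrak L^{t'}]\subset\mathfrak L^{t+t'}$ and $\mathfrak L^{-\lambda}=\mathfrak L$;
- $\mathfrak L^t\neq0$ for $t<\lambda$, and $\mathfrak L^t=0$ for $t>\lambda$;
- the elements of $\mathfrak L^t$ are nilpotent operators if $t>0$.

Hence $\mathcal J=\mathfrak L^{0.8\lambda}$ is abelian, and $(\mathrm{ad}\,x)^3=0$ for $x\in\mathcal J$. In case (ii), $\mathcal J=\mathfrak L^{0.9\lambda}=\mathfrak L_2(e)$.

*Powers.* Take $0\neq E\in\mathfrak L^{0.9\lambda}$. Put $X=\mathrm{ad}\,E$, $D=\frac12\mathrm{ad}[E,E^*]$ and $E_n=D^nE$. For $Y=\mathrm{ad}\,y$, expanding $\mathrm{ad}(X^3y)=0$ gives $X^2YX=XYX^2$, so that $[X,Y]X^2=X^2YX$. Thus $D$ preserves $X^2\mathfrak L$. Since $DE=-\frac12X^2E^*$ and $X^2\mathfrak L\subset\mathcal J$, all the $E_n$ lie in $\mathcal J$.

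We claim that $k_{l,m}=[E_l,E_m^*]$ depends only on $l+m$. We have $Dk_{l,m}=k_{l+1,m}-k_{l,m+1}$. Suppose that $k_{l,m}=k_N$ whenever $l+m=N$. Then $k_N$ is self-adjoint, and $[k_N,E]=2E_{N+1}$ because $[E_N,E]=0$. Hence
$$Dk_N=-\tfrac12[k_N,[E,E^*]]=-(k_{N+1,0}-k_{0,N+1})=-(N+1)Dk_N.$$
So $Dk_N=0$, which is the claim for $N+1$. It also follows that $[k_N,E_n]=2E_{N+n+1}$. For polynomials $f,g$ in a variable $t$, write $E_f=f(D)E$. We have proved
$$[E_f,E_g^*]=[E_{f\bar g},E^*],\qquad [[E_f,E^*],E_g]=2E_{tfg}.\tag{3.1}$$

*Functional calculus.* Let $\mathcal E$ be the norm closure of the span of the $E_n$. For real $f$, the operator $[E_f,E^*]$ is self-adjoint, and its adjoint action on $\mathcal E$ is $2Df(D)$. Hence $e^{iq(D)}$ is an isometry of $\mathcal E$ for every real polynomial $q$. In particular, the spectrum $\sigma$ of $D|_{\mathcal E}$ is real.

If $|q|<1$ on $\sigma$, then $\phi=\arcsin q(D)$ is a norm limit of real polynomials in $D$. So $q(D)=\sin\phi$ has norm at most $1$ on $\mathcal E$. Therefore $\|E_f\|\le2\|E\|\sup_\sigma|f|$ for all polynomials $f$.

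By the Riesz theorem, $f\mapsto E_f$ extends to bounded Borel functions on $\sigma$, with values in $\mathcal J$. The extension takes bounded pointwise convergence to ultraweak convergence. The identities (3.1) persist, by passing to the limit in one variable at a time. Write $m(S)=E_{1_S}$ for the resulting vector measure.

*Triples.* The nilpotent operator $x=m(\{0\})$ satisfies $[[x,x^*],x]=0$. It is normal by (b), hence zero.

Let $S$ be a Borel set on one side of $0$, at positive distance from $0$, with $m(S)\neq0$. Put $e_S=E_{|t|^{-1/2}1_S}$ and $h_S=[e_S,e_S^*]$. By (3.1), $e_S\ne0$ and $[h_S,e_S]=\pm2e_S$, according to the side on which $S$ lies.

The minus sign is impossible. In that case $e_S^*$ would vanish on the spectral subspace near the top of the spectrum of $h_S$, forcing $h_S\le0$. Similarly $e_S$ would vanish near the bottom, forcing $h_S\ge0$. So $h_S=0$ and $e_S=0$.

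Thus $m$ is carried by $(0,\infty)$, and each $e_S$ is a triple in $\mathcal J$. This proves (i). Moreover, disjoint sets give commuting triples by (3.1).

If (ii) fails, then for every non zero $E\in\mathfrak L_2(e)$ the measure $m$ is concentrated at one point. So $[[E,E^*],E]\in\mathbb RE$. Differentiating at $E=e$ in the direction $x\in\mathfrak L_2(e)$ gives
$$x+\tfrac12[[e,x^*],e]\in\mathbb Re.$$
Replacing $x$ by $ix$ and combining the two relations, we get $x\in\mathbb Ce$. So $e$ is extremal, a contradiction. •

• *Long frames*

We need the following theorem of Zelmanov and Kostrikin [ZK], in the form of [CSUW, Theorem 4.1]: *a complex Lie algebra $\mathfrak s$ generated by finitely many elements $x$ with $[x,[x,\mathfrak s]]\subset\mathbb Cx$ is finite dimensional.* We also use the fact that a finite dimensional Lie algebra of operators stable under adjoints is reductive.

**Proposition 2.** *If the quotient of $\mathfrak L$ by its centre is infinite dimensional, then $\mathfrak L$ has a frame of each length $n\le8$.*

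**Proof:** We argue by induction on $n$ and distinguish three cases.

1) *There is no extremal triple.* Lemma 5 (i) gives a frame of length one. Given a frame $(e_1,\dots,e_k)$, choose commuting triples $e',e''\in\mathfrak L_2(e_1)$. They have weight $(2,0,\dots,0)$, so they commute with $e_2,\dots,e_k$. The sum $e'+e''+e_2+\dots+e_k$ has weight $2$ for $\sum h_i$, so the cube of its adjoint action vanishes. We have thus lengthened the frame by one.

2) *Some extremal triple $e$ generates a finite dimensional ideal $\mathfrak s$.* This ideal is stable under adjoints and perfect, hence semisimple. So $\mathfrak L=\mathfrak s\oplus\mathfrak c$, where $\mathfrak c$ is the centralizer of $\mathfrak s$. Add $e$ to a frame of length $n-1$ in $\mathfrak c$.

3) *Some extremal triple $e$ generates an infinite dimensional ideal.* Consider the conjugates $e'$ of $e$ under products of exponentials of skew elements of $\mathfrak L$, subject to $[e',e^*]\ne0$. They include all conjugates close to $e$. Their span is infinite dimensional, since otherwise it would contain the ideal generated by $e$.

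Finitely many of these conjugates, including $e$, generate with their adjoints a finite dimensional semisimple Lie algebra $\mathfrak s$, whose dimension can be made as large as we wish. Each generator lies in a single simple factor, since its components all belong to $\mathfrak L_2(e')=\mathbb Ce'$. The condition $[e',e^*]\ne0$ then shows that $\mathfrak s$ is simple. Moreover $e$ is a highest root vector of $\mathfrak s$, because it spans the top eigenspace of $\mathrm{ad}\,h$.

We may therefore assume that $\mathfrak s$ is classical of rank at least $16$. It contains eight commuting long root triples $e_1,\dots,e_8$ whose coroots can be permuted arbitrarily by the Weyl group. One takes the roots $\varepsilon_{2i-1}-\varepsilon_{2i}$ in types A, B, D and the roots $2\varepsilon_i$ in type C. These triples are conjugate to $e$, hence extremal in $\mathfrak L$. We show that they form a frame.

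The set of weights of $\mathfrak L$ is invariant under permutations and sign changes. By extremality, a weight with an entry $\pm2$ has all its other entries zero. The remaining weights have entries in $\{0,\pm1\}$.

Let $\beta,\gamma$ be two of the latter, with $\beta_1=1$ and $\gamma_1=-1$. Put $\beta'=(1,-\beta_2,\dots,-\beta_8)$. We claim that
$$\beta+\gamma\ \text{ or }\ \beta'+\gamma\ \text{ is a weight of }\mathfrak L.\tag{3.2}$$
Take $B\neq0$ of weight $\beta$, and let $B'=[e_1,B^*]$, which has weight $\beta'$. Then $[B,B']\in\mathbb Ce_1$, and
$$[e_1^*,[B,B']]=[B,B^*]+[B',B'^*].$$
On the lowest eigenspace of $h_1$ on which $B$ or $B'$ is non zero, the right side equals $-B^*B-B'^*B'\ne0$. So $[B,B']$ is a non zero multiple of $e_1$. If $B''\ne0$ has weight $\gamma$, then $[e_1,B'']\ne0$, and the Jacobi identity gives (3.2).

Let $s$ be the largest size of the support of a weight with entries in $\{0,\pm1\}$.

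If $s\ge5$, take $\beta_1=\dots=\beta_5=1$, and obtain $\gamma$ from $\beta$ by changing the signs of entries $1,4,5$. Both sums in (3.2) then have two entries of modulus $2$, which is impossible.

If $s=3$ or $4$, take $\beta,\gamma$ with supports of size $s$ meeting only in the index $1$. Both sums then have entries in $\{0,\pm1\}$ and support of size $2s-2>s$, which is again impossible.

Hence $s\le2$, and $(e_1,\dots,e_8)$ is a frame. •

## 4. Lie algebras acting transitively on the sphere

*We classify the closed Lie algebras of skew operators without flat pairs, that is, those for which $\mathfrak ga$ is dense in $a^\perp$ for every $a\ne0$. This completes the algebraic form of Berger's theorem.*

**Theorem 2.** *Let $H$ be infinite dimensional, and let $\mathfrak g$ be a closed Lie algebra of skew operators on $H$ without flat pairs. Then, for a suitable complex or quaternionic structure where needed, $\mathfrak g$ is one of*
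$$\mathfrak o(H),\quad\mathfrak u(H),\quad\mathfrak{sp}(H),\quad\mathfrak{sp}(H)\oplus\mathfrak u(1),\quad\mathfrak{sp}(H)\oplus\mathfrak{sp}(1).$$

**Proof:** The algebra $\mathfrak g$ is irreducible and infinite dimensional, and its centre is finite dimensional by (a). By Proposition 2, its complexification $\mathfrak L$ has a frame $(e_1,\dots,e_8)$. The operators $ih_j$ are skew-adjoint elements of $\mathfrak L$, so they lie in $\mathfrak g$.

*A decomposition into three pieces.* Let $x,y$ be weights of $V$. Then
$$|x-y|\le2\quad\text{or}\quad|x+y|\le2.\tag{4.1}$$
Otherwise, unit vectors in $H\cap(V_x+V_{-x})$ and $H\cap(V_y+V_{-y})$ would form a flat pair.

It follows that a weight has at most three non zero entries: if it had four, changing two signs would contradict (4.1). It also follows that
$$\sum_i\big||x_i|-|y_i|\big|\le2.\tag{4.2}$$

Let $S$ be the support of one weight. By (4.2), every weight $y$ satisfies $\sum_{i\notin S}|y_i|\le2$. If equality holds for some $y$, let $S'=S\cup\mathrm{supp}\,y$; otherwise let $S'=S$. Then $S'$ has at most five elements, and every weight $z$ satisfies $\sum_{i\notin S'}|z_i|\le1$. Indeed, if this sum were $2$, then $z$ would vanish on $S'\setminus S$, and $y,z$ would violate (4.2).

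After renumbering, we therefore have $|z_1|+|z_2|+|z_3|\le1$ for all weights $z$. Let $H_1,H_2\subset H$ be the ranges of $ih_1,ih_2$, and let $H_3=(H_1\oplus H_2)^\perp$. These three spaces are mutually orthogonal, and they are non zero since $H_3$ contains the range of $ih_3$. Let $P_1,P_2,P_3$ be the corresponding projections.

The involutions $e^{\pi ih_j}=1-2P_j$, $j=1,2$, normalize $\mathfrak g$. So $\mathfrak g$ is the sum of its block diagonal part and of the three spaces $\{B-B^*:B\in\mathfrak g_{ij}\}$, where
$$\mathfrak g_{ij}=P_i\mathfrak gP_j\qquad(i\neq j).$$
Each $\mathfrak g_{ij}$ is closed, and $\mathfrak g_{ij}^*=\mathfrak g_{ji}$. Taking brackets, we find
$$\mathfrak g_{ij}\mathfrak g_{jk}\subset\mathfrak g_{ik}\qquad(i,j,k\text{ distinct}).\tag{4.3}$$
Since there are no flat pairs, $\mathfrak g_{ij}x$ is dense in $H_i$ for every non zero $x\in H_j$.

*An associative algebra.* Let $i,j,k$ be distinct. The self-adjoint algebra generated by $\mathfrak g_{jk}\mathfrak g_{kj}$ is non degenerate on $H_j$, so its closure contains $P_j$. By (4.3), it follows that $\mathfrak g_{ij}$ is the closed span of $\mathfrak g_{ik}\mathfrak g_{kj}$. Consequently $\mathfrak g_{ij}\mathfrak g_{ji}\mathfrak g_{ij}$ lies in the closed span of
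$$\mathfrak g_{ij}\mathfrak g_{jk}\mathfrak g_{ki}\mathfrak g_{ij}\subset\mathfrak g_{ik}\mathfrak g_{kj}\subset\mathfrak g_{ij}.$$
This inclusion and (4.3) allow us to shorten any product of blocks mapping $H_j$ to $H_i$ until it lies in $\mathfrak g_{ij}$.

So the closed associative algebra $\mathcal N$ generated by all the $\mathfrak g_{ij}$ satisfies $P_i\mathcal NP_j=\mathfrak g_{ij}$ for $i\ne j$. It contains the $P_i$ and is irreducible. By (a), it is the algebra of all $\mathbb D$-linear operators, where $\mathbb D$ is its commutant.

Hence $\mathfrak g$ contains all block off-diagonal elements of $\mathfrak u_{\mathbb D}(H)$. In an adapted $\mathbb D$-basis, these generate $\mathfrak{so}(n)$, $\mathfrak{su}(n)$ or $\mathfrak{sp}(n)$ on every finite set of basis vectors. Since $H$ is infinite dimensional, the union of these algebras is ultraweakly dense in $\mathfrak u_{\mathbb D}(H)$. So $\mathfrak g\supset\mathfrak u_{\mathbb D}(H)$.

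Finally, a block diagonal element $A\in\mathfrak g$ normalizes $\mathcal N$, so it induces a derivation of $\mathbb D$. This derivation is $\mathrm{ad}\,q$ for some imaginary $q\in\mathbb D$, and then $A-q\in\mathfrak u_{\mathbb D}(H)$. Hence either $\mathfrak g=\mathfrak u_{\mathbb D}(H)$, or $\mathbb D=\mathbb H$ and $\mathfrak g$ is the sum of $\mathfrak{sp}(H)$ and a subalgebra of $\mathfrak{sp}(1)$. •

**Corollary 2.** *Let $(\mathfrak g,\mathcal R)$ be an irreducible holonomy system on an infinite dimensional space. If it has a flat pair, then $\mathfrak g\cdot\mathcal R=0$. Otherwise $\mathfrak g$ is $\mathfrak o(H)$, $\mathfrak u(H)$, $\mathfrak{sp}(H)$ or $\mathfrak{sp}(H)\oplus\mathfrak{sp}(1)$.*

**Proof:** By Theorems 1 and 2, we only need to exclude $\mathfrak g=\mathfrak{sp}(H)\oplus\mathbb RI$. This is done as in finite dimensions.

Let $E\subset V$ be the $i$-eigenspace of $I$. Let $J\in\mathbb H$ be a complex structure anticommuting with $I$, and put $\omega(x,y)=(Jx,y)$. This is a non degenerate skew form on $E$, and for $A\in\mathfrak L$,
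$$\omega(Ax,y)+\omega(x,Ay)=\chi(A)\,\omega(x,y),$$
where $\chi$ is a continuous linear form with $\chi(I)\ne0$.

Since $(\mathfrak LE,E)=0$, we have $R(E,E)=0$. Hence $R(x,u)y$ is symmetric in $x,y\in E$ for every $u\in V$. Alternating the above identity for $A=R(\cdot,u)$ gives $\chi(R(\cdot,u))\wedge\omega=0$ on $E$. As $\dim E>2$, we get $\chi(R(x,u))=0$ for $x\in E$. Also $R(\bar E,\bar E)=0$. So $\chi$ vanishes on all values of $\mathcal R$, hence on $\mathfrak g$, a contradiction. •

## 5. The holonomy of a Hilbert manifold

*We now pass from curvature tensors to parallel transport and prove the main theorem.*

• *The holonomy algebra*

Consider a smooth bundle of real Hilbert spaces over a connected Hilbert manifold, with a metric connection of curvature $\Omega$. Let $H$ be the fibre at a point $p$, and let $\mathrm{Hol}^0$ be the group of parallel transports along contractible piecewise smooth loops at $p$.

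Let $\mathfrak h$ be the norm closed span of the operators $\tau^{-1}\Omega(u,v)\tau$, where $\tau$ runs over parallel transports along paths starting at $p$. Let $\mathfrak g$ be the ultraweak closure of $\mathfrak h$.

We write $SO_c(H)$, $U_c(H)$, $Sp_c(H)$ for the identity components of the groups of $\mathbb D$-linear orthogonal operators of the form $1+$ compact. Strong closures are taken inside $O(H)$.

The following is a version of the Ambrose–Singer theorem [AS]; compare [Ma].

**Lemma 6.** *The spaces $\mathfrak h$ and $\mathfrak g$ are Lie algebras. The group $\mathrm{Hol}^0$ has the same norm closure as the group generated by $\exp\mathfrak h$, and the same strong closure as the group generated by $\exp\mathfrak g$.*

*If all curvature operators are compact and $\mathfrak g=\mathfrak u_{\mathbb D}(H)$, then the norm closure of $\mathrm{Hol}^0$ is $SO_c(H)$, $U_c(H)$ or $Sp_c(H)$ respectively.*

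**Proof:** Going out along a path, around a small parallelogram of area $t$, and back produces the holonomy $1\pm t\,\tau^{-1}\Omega(u,v)\tau+o(t)$, the error being in norm. As holonomy normalizes $\mathfrak h$, differentiation shows that $\mathfrak h$ is a Lie algebra. Then so is $\mathfrak g$. By the Lie product formula, $\exp\mathfrak h$ lies in the norm closure of $\mathrm{Hol}^0$.

Conversely, let $\tau_s$ be the holonomy along a homotopy of loops starting from the constant loop. Then $\tau_s^{-1}\partial_s\tau_s$ is an integral of operators $\tau^{-1}\Omega(u,v)\tau$, so it lies in $\mathfrak h$. Thus $\tau_1$ is a norm limit of products of elements of $\exp\mathfrak h$.

Every element of $\mathfrak g$ is a strong limit of a net in the convex set $\mathfrak h$. Strong convergence of skew operators implies strong resolvent convergence, hence strong convergence of their exponentials. This gives the assertion on strong closures.

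If $\mathfrak h$ consists of compact operators, it contains every compact element of $\mathfrak g$. This follows from the Hahn–Banach theorem, since norm continuous linear forms on compact operators are given by trace class operators. The last assertion follows. •

• *Berger's theorem*

By a Riemannian Hilbert manifold we mean a smooth Hilbert manifold with a smooth metric defining the topology of the tangent spaces. Its curvature $R$ is then a bounded 4-linear form at each point.

**Theorem 3.** *Let $X$ be a connected infinite dimensional Riemannian Hilbert manifold, and let $H=T_pX$. Assume that $\mathrm{Hol}^0$ is irreducible and that $\nabla R$ does not vanish identically. Then $\mathfrak g$ is $\mathfrak o(H)$, $\mathfrak u(H)$, $\mathfrak{sp}(H)$ or $\mathfrak{sp}(H)\oplus\mathfrak{sp}(1)$, and the strong closure of $\mathrm{Hol}^0$ is respectively*
$$O(H),\qquad U(H),\qquad Sp(H),\qquad Sp(H)\cdot Sp(1).$$
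*If moreover all curvature operators are compact, the norm closure of $\mathrm{Hol}^0$ is $SO_c(H)$, $U_c(H)$ or $Sp_c(H)$.*

**Proof:** Parallel transport identifies the holonomy algebras at different points, so we may assume $\nabla R\neq0$ at $p$. Let $\mathcal R$ be the space of all curvature tensors on $H$ with values in $\mathfrak g$. It contains the parallel translates of the curvature of $X$, and the tensors $S_x=\nabla_xR$. So $(\mathfrak g,\mathcal R)$ is a holonomy system. It is irreducible by Lemma 6.

Suppose that $(a,b)$ is a flat pair. By Theorem 1, every $S_x$ is $\mathfrak g$-invariant. Since $S_z(a,b)=0$ for all $z$, the second Bianchi identity gives
$$S_a(b,\cdot)=S_b(a,\cdot).$$
We claim that $S_a=0$. If not, the invariant subspace $\{y:S_a(y,\cdot)=0\}$ is zero. Consider
$$W=\{(x,y)\in H\oplus H:\ S_b(x,\cdot)=S_a(y,\cdot)\}.$$
This closed invariant subspace contains $(a,b)$ and meets $0\oplus H$ trivially. The projection onto $W$ is a $2\times2$ matrix over the commutant $\mathbb D$ of $\mathfrak g$. So $W$ is the graph of an element $J\in\mathbb D$. Since $b=Ja$ is a unit vector orthogonal to $a$, the operator $J$ is an orthogonal complex structure.

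The values of $S_a$ commute with $J$. By the pair symmetry, $S_a(Jx,y)$ is therefore symmetric in $x,y$. But it equals $S_b(x,y)$, which is skew. Hence $S_a=0$, which proves the claim.

The vectors belonging to flat pairs form a set invariant under $\exp\mathfrak g$, so they span a dense subspace. Thus $\nabla R=0$ at $p$, a contradiction.

There is therefore no flat pair, and Corollary 2 gives the list of Lie algebras. In infinite dimensions, the exponentials of $\mathfrak u_{\mathbb D}(H)$ generate a strongly dense subgroup of $O(H)$, $U(H)$ or $Sp(H)$. So Lemma 6 gives the list of groups.

A compact element of $\mathfrak{sp}(H)\oplus\mathfrak{sp}(1)$ has compact commutators with $\mathbb H$, so it lies in $\mathfrak{sp}(H)$. The fourth algebra therefore cannot occur when the curvature operators are compact, and Lemma 6 gives the last assertion. •

## 6. The holonomy of current groups

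Let $M$ be a closed connected Riemannian manifold of positive dimension, and let $s>\frac12\dim M$. Let $G$ be a compact connected Lie group with simple Lie algebra $\mathfrak k$, equipped with minus its Killing form. Put $Q=\Delta+P$, where $P$ is the projection onto constants.

As in [F] and [CDMP, section 7], we give $H^s(M,G)$ the left invariant metric defined by $\langle Q^{s/2}u,Q^{s/2}v\rangle_{L^2}$ on $H=H^s(M,\mathfrak k)$. Its Levi-Civita connection and its curvature are
$$\theta(u)=\tfrac12\big(\mathrm{ad}_u+Q^{-s}\mathrm{ad}_uQ^s-Q^{-s}\mathrm{ad}_{Q^su}\big),\qquad R(u,v)=[\theta(u),\theta(v)]-\theta([u,v]).$$

For smooth $u$, the operator $\theta(u)-\mathrm{ad}_u$ is pseudo-differential of negative order. By continuity it is compact for all $u\in H$, and so all curvature operators are compact. For constants $a,b\in\mathfrak k$,
$$\theta(a)=(1-\tfrac12Q^{-s})\,\mathrm{ad}_a,\qquad R(a,b)=-\tfrac12Q^{-s}(1-\tfrac12Q^{-s})\,\mathrm{ad}_{[a,b]}.\tag{6.1}$$

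**Theorem 4.** *The restricted holonomy group of $H^s(M,G)$ has norm closure $SO_c(H)$ and strong closure $O(H)$.*

**Proof:** In the left trivialization, parallel transport along $\exp(tu)$ is $e^{-t\theta(u)}$. Hence $\theta(u)$ normalizes $\mathfrak g$. So does $\mathrm{ad}_a$, since conjugation by constants is an isometry.

Let $P_\lambda$ be the eigenprojections of $Q$. By (6.1) and $[\mathfrak k,\mathfrak k]=\mathfrak k$, the norm closed Lie algebra generated by the $\theta(a)$ and the $\mathrm{ad}_a$ contains all $Q^{-ns}\mathrm{ad}_a$. It therefore contains all the finite rank operators $P_\lambda\mathrm{ad}_a$.

*The holonomy is irreducible.* Let $H=W_1\oplus W_2$ be an orthogonal decomposition invariant under all $\theta(u)$ and $\mathrm{ad}_a$. Since $\mathrm{ad}\,\mathfrak k$ generates $\mathrm{End}(\mathfrak k)$, we have $W_j=F_j\otimes\mathfrak k$. The spaces $F_j\subset H^s(M,\mathbb R)$ are stable under the $P_\lambda$, so they are also orthogonal in $L^2$.

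As $[u,v]=\theta(u)v-\theta(v)u$, each $W_j$ is a Lie subalgebra. So each $F_j$ is closed under products. For $f_j\in F_j$ we get $\int f_1^2f_2^2=0$, that is, $f_1f_2=0$. Write $1=f_1+f_2$. These functions are continuous and $M$ is connected, so one of them equals $1$, say $f_1$. Then $F_2=0$.

Since $R\ne0$, Proposition 1 now shows that $\mathfrak g$ is irreducible.

*The metric is not locally symmetric.* Otherwise $\theta(a)\cdot R=\nabla_aR=0$. We also have $\mathrm{ad}_a\cdot R=0$. Hence $B\cdot R=0$ for $B=P_\lambda\mathrm{ad}_c$, $c\in\mathfrak k$. Choose $\lambda\neq1$ with $\lambda^{-s}\ne2$. Then $B$ kills the constants, so it commutes with all $R(a,b)$. This contradicts (6.1).

By Theorem 3, $\mathfrak g=\mathfrak u_{\mathbb D}(H)$ for some $\mathbb D$.

*There is no invariant complex structure.* Any operator normalizing $\mathfrak g$ normalizes $\mathbb D$. The finite rank operators $P_\lambda\mathrm{ad}_a$ therefore commute with $\mathbb D$, and so does their strong sum $\mathrm{ad}_a$. For $J\in\mathbb D$ it follows that
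$$[\theta([a,u]),J]=[\mathrm{ad}_a,[\theta(u),J]]=0.$$
As the $[a,u]$ span $H$, all the $\theta(u)$ commute with $\mathbb D$.

If $J\in\mathbb D$ were a complex structure, the left invariant form $\omega=\langle J\cdot,\cdot\rangle$ would thus be parallel, hence closed. It would also be invariant under $\mathrm{ad}_a$. These two properties give $\omega([u,v],a)=0$ for all $u,v\in H$, so $\omega(\cdot,a)=0$. This is absurd. Hence $\mathbb D=\mathbb R$, and Theorem 3 concludes the proof. •

## 7. The holonomy of the Kähler loop group

*The $H^{1/2}$ metric does not define the manifold topology of the based loop group, so Theorem 3 does not apply as it stands. We check that the curvature is nevertheless bounded and apply Corollary 2.*

• *The curvature*

Let $X$ be the identity component of the group of based $H^1$ loops in $G$. Let $H$ be the space of $\mathfrak k$-valued $H^{1/2}$ loops modulo constants. Then $V=H_+\oplus H_-$, where $H_+$ consists of the series $\sum_{n\ge1}u_nz^n$ with square norm $\sum n|u_n|^2<\infty$. Let $J$ be the corresponding complex structure and $D=z\frac d{dz}$.

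The Levi-Civita connection commutes with $J$. It is given on $H_+$ by ([F], [CDMP, Lemma 7])
$$\theta(u)=D^{-1}\mathrm{ad}_uD,\qquad\theta(\bar u)=\pi_+\mathrm{ad}_{\bar u}\qquad(u\in H_+),$$
where $\pi_+$ is the projection onto $H_+$, and constants act by $\mathrm{ad}$. Since $H^1$ functions are multipliers of $H^{1/2}$, this is a smooth metric connection on the Hilbert bundle $X\times H$, to which Lemma 6 applies.

The curvature has type $(1,1)$. Let $a,b,c\in\mathfrak k_{\mathbb C}$, let $m,n,p\ge1$, and put $q=m+n-p$. Then $R(az^m,bz^{-p})\,cz^n=0$ if $q\le0$. For $q\ge1$ it equals
$$\Big(\frac{(n-p)_+}{q}[a,[b,c]]-\frac n{m+n}[b,[a,c]]-\frac{\min(n,q)}q[[a,b],c]\Big)z^q.$$
By the Jacobi identity, this gives
$$R(az^m,bz^{-p})\,cz^n=\frac1q\big(-\mu\,[a,[b,c]]+\mu'\,[b,[a,c]]\big)z^q,\tag{7.1}$$
where
$$\mu=\min(m,n,p,q),\qquad\mu'=\frac{\min(n,q)\min(m,p)}{m+n}<\mu.$$

**Lemma 7.** *The curvature extends to a bounded 4-linear form on $H$, and its values are compact operators.*

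**Proof:** For $u\in H_+$, let $\Gamma_u$ be the Hankel matrix $(|u_{i+j-1}|)_{i,j\ge1}$. Its Hilbert–Schmidt norm is $\|u\|$. By (7.1), for $u,v,x,y\in H_+$,
$$|R(u,\bar v,x,\bar y)|\le C\sum_{m+n=p+q}\min(m,n,p,q)\,|u_m||v_p||x_n||y_q|=C\,\mathrm{tr}(\Gamma_u\Gamma_v\Gamma_x\Gamma_y),$$
where $C$ depends only on $\mathfrak k$. This is at most $C\|u\|\|v\|\|x\|\|y\|$.

For fixed $m,p$, the operator (7.1) is a weighted shift whose weights tend to $0$, so it is compact. The general case follows by density. •

• *The holonomy group*

**Theorem 5.** *The restricted holonomy group of the $H^{1/2}$ loop group has norm closure $U_c(H)$ and strong closure $U(H)$.*

**Proof:** By Lemma 7, the curvature tensors with values in $\mathfrak g$ form a holonomy system with Lie algebra $\mathfrak g$. Let $(\xi_\alpha)$ be an orthonormal basis of $\mathfrak k$, so that $\sum\mathrm{ad}_{\xi_\alpha}^2=-1$. Put
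$$K=\sum_\alpha R(\xi_\alpha z,\xi_\alpha z^{-1}),$$
so that $iK\in\mathfrak g$. By (7.1), $K$ acts on $z^{\pm n}\mathfrak k_{\mathbb C}$ by the scalar $\pm\gamma_n$, where
$$\gamma_n=\frac1{n(n+1)}.$$

Consider the decomposition of Proposition 1. Since $K$ is injective, $H_0=0$. Each $H_i$ is stable under $iK$ and under conjugation by constants. It is therefore a sum of blocks $H\cap(z^n\mathfrak k_{\mathbb C}+z^{-n}\mathfrak k_{\mathbb C})$. Taking $a=b\ne0$ in (7.1) shows that $R(az^m,az^{-p})\ne0$ for all $m,p$. So all blocks lie in the same $H_i$, and $\mathfrak g$ is irreducible.

The component $(m,n,p,q)=(1,3,2,2)$ of $R$ is non zero, and
$$\gamma_1+\gamma_3-2\gamma_2=\tfrac14\ne0.$$
So $K\cdot R\ne0$. By Corollary 2, and since $\mathfrak g$ commutes with $J$, we have $\mathfrak g=\mathfrak u(H)$ or $\mathfrak{sp}(H)$.

In the second case, a complex structure anticommuting with $J$ would commute with $K$ and exchange $H_+$ with $H_-$. This is impossible, because $K$ is positive on $H_+$ and negative on $H_-$. Hence $\mathfrak g=\mathfrak u(H)$, and Lemmas 6 and 7 conclude the proof. •

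*Remark.* The operator $K$ has trace $\dim G$ on $H_+$. This is the value $\sum_\alpha r_1^Q(\xi_\alpha z,\xi_\alpha z^{-1})$ of the weighted first Chern form computed in [CDMP, Proposition 8]. The curvature operator which rules out hyperkähler holonomy is thus one that detects the first Chern form.
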